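\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ind}{\mathbf1}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\Fh}{\widehat F}
\newcommand{\Pt}{\widetilde P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}

\title{Half-space polynuclear growth:\\a multi-time Fredholm--Pfaffian formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the joint distribution of half-space polynuclear growth at any finite set of space-time points, for every boundary nucleation rate and every deterministic upper semicontinuous step profile. The answer is a contour integral of a Fredholm Pfaffian, which at equal times reduces to the formula of Chen and Zhang. The same formula holds for inhomogeneous geometric last-passage percolation in half-space. For a narrow wedge we prove convergence under $1:2:3$ scaling, and so obtain the multi-time distribution of the half-space KPZ fixed point.
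\end{abstract}

\maketitle

\section{Introduction}
\subsection{Overview}
Exact formulas for growth models in the Kardar--Parisi--Zhang (KPZ) class are much harder to obtain in the time direction than in the space direction. In full space, Matetski, Quastel, and Remenik expressed the one-time laws from general initial data through random walk hitting operators, for TASEP and the KPZ fixed point~\cite{MQR21} and for polynuclear growth (PNG)~\cite{MQR}. Joint laws at different times were computed by Johansson~\cite{Joh19} and Johansson and Rahman~\cite{JR21} for discrete droplet PNG, by Baik and Liu~\cite{BL19} for periodic TASEP, and by Liu~\cite{Liu22} for TASEP on the line. Liao and Liu~\cite{LL} treated the KPZ fixed point with compactly supported initial data; their introduction also describes work of Rahman on Brownian data. These multi-time laws are contour integrals of determinants.

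In half-space, Pfaffian formulas for the droplet go back to Rains~\cite{Rains} and Sasamoto and Imamura~\cite{SI04}. Baik, Barraquand, Corwin, and Suidan~\cite{BBCS} treated last-passage percolation from the corner along space-like paths. General initial data were considered for TASEP by Zhang~\cite{Zhang} and by de Gier, Mead, Remenik, and Wheeler~\cite{GMRW}. The work closest to ours is that of Chen and Zhang~\cite{CZ}, who found the one-time multipoint law of half-space PNG for general initial profiles and all boundary rates. Dauvergne and Zhang~\cite{DZ} constructed the half-space directed landscape, and Chen~\cite{Chen} proved that half-space PNG converges to it and to the half-space KPZ fixed point. The two-time covariance was studied in~\cite{BKL,FO}. To our knowledge, no exact joint law at time-like separated points has been obtained for a half-space KPZ model.

In this paper, we extend the main theorem of~\cite{CZ} from points at one time to arbitrary space-time points, keeping all its initial profiles and boundary rates (Theorem~\ref{thm:main}). We prove the same formula for geometric last-passage percolation with inhomogeneous parameters (Theorem~\ref{thm:lattice}). For narrow wedge data we also compute the scaling limit (Theorem~\ref{thm:limit}).

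\subsection{The half-space PNG model}
We use the normalization of~\cite{CZ}. Let $\mathcal X$ be the set of upper semicontinuous $h_0:[0,\infty)\to\Z\cup\{-\infty\}$ that are locally constant outside a locally finite set. Nucleations form a Poisson process in $\{t>0,\ x\ge0\}$, with intensity $2\,dt\,dx$ in the bulk and $c\,dt$ on the wall $x=0$, where $c\ge0$. A nucleation raises the height at its position by one, and islands spread at unit speed. Equivalently,
\begin{equation}\label{eq:variational}
 h(t,x)=\max_\pi\bigl\{h_0(\pi(0))+\#\{\text{nucleations on the graph of }\pi\}\bigr\},
\end{equation}
where $\pi:[0,t]\to[0,\infty)$ runs over the $1$-Lipschitz paths with $\pi(t)=x$.

\subsection{The multi-time Pfaffian formula}\label{subsec:formula}
Operators act on sequences indexed by $\Z$, and $*$ is the transpose. Put $\tau_\pm f(z)=f(z\pm1)$ and
\[
 \Delta=\tau_++\tau_--2I,\qquad S_{t,x}=e^{t(\tau_+-\tau_-)+x\Delta}.
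\]
Let $1_r$ and $\overline1^r$ be the projections onto $z>r$ and $z\le r$. The boundary rate enters through two operators from~\cite{CZ}, where $G$ is called $H_-^{-1}$:
\[
 H=\frac12\sum_{i\ge1}c^{i-1}(\tau_+^i-\tau_-^i),\qquad
 G=2(I-c\tau_+)(I-c\tau_-)\sum_{i\ge0}\tau_-^{2i+1}.
\]
Both are defined entrywise for all $c$. The matrix $G$ is lower triangular with bounded entries.

Let $X$ be the random walk with generator $\Delta$. For $0\le y\le s$, set
\begin{equation}\label{eq:hit}
\begin{gathered}
 P_{y,s}(z,z')=\mathbb P\bigl(X\le h_0\text{ somewhere on }[y,s],\ X(s)=z'\bigm|X(y)=z\bigr),\\
 \Pt_{y,s}=e^{y\Delta}P_{y,s}e^{-s\Delta}.
\end{gathered}
\end{equation}
For $y>s$, set $\Pt_{y,s}=0$.

\medskip\noindent\textbf{Observations and rays.}
Fix $t_k>0$, $x_k\ge0$, and $r_k\in\Z$ for $1\le k\le n$. To observation $k$ we attach two labels $k^-$ and $k^+$, called \emph{rays}, which stand for the two sides of its backward light cone. Put
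\[
 s_{k^\pm}=t_k\pm x_k,\qquad y_a=\max\{0,-s_a\}\quad\text{for a ray }a.
\]
Order the $2n$ rays by the value of $s_a$, breaking ties in any way such that $k^-<k^+$. Write $k\prec l$ if $k^-<l^-$ and $k^+<l^+$. In that case $h(t_k,x_k)\le h(t_l,x_l)$, so the constraint $h(t_k,x_k)\le r_k$ is redundant if $r_k>r_l$. After deleting such constraints, we may assume without loss of generality that
\begin{equation}\label{eq:reduced}
 k\prec l\quad\Longrightarrow\quad r_k\le r_l.
\end{equation}

\medskip\noindent\textbf{The multi-time kernel.}
Let $S_k=S_{t_k,x_k}$ and $\Pi_k=S_k\overline1^{r_k}S_k^{-1}$, and define
\[
 F_{k^+}=S_k1_{r_k},\quad \Fh_{k^+}=HS_k1_{r_k},\qquad
 F_{k^-}=G(S_k^*)^{-1}1_{r_k},\quad \Fh_{k^-}=(S_k^*)^{-1}1_{r_k}.
\]
For $\theta\in(\mathbb C\setminus\{0\})^n$ and any ray $b$, put
\[
 w_j(b)=\prod_{k:\ k^-<j^-,\ k^+<b}\theta_k,\qquad
 \kappa_{j^-}=1-\theta_j^{-1},\qquad\kappa_{j^+}=1.
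\]
Now let $a$ be a ray of observation $l$ and $b$ a ray of observation $j$. The initial profile appears in the \emph{dressed hitting operator}
\begin{equation}\label{eq:T}
 T_b(y)=w_j(b)\Pt_{y,s_b}+\sum_{k:\ k^-<j^-,\ k^+<b}(1-\theta_k)w_j(k^+)
   \bigl[\Pi_k+\Pt_{y,s_{k^+}}(I-\Pi_k)\bigr].
\end{equation}
Set $Y_{ab}=T_b(y_a)F_b$. We also need the operators
\begin{equation}\label{eq:C}
 C_{l^+b}=0,\qquad
 C_{l^-b}=\sum_{\substack{k:\ l^-<k^-<j^-\\k^+<\min\{b,\,l^+\}}}
       (1-\theta_k)\frac{w_j(k^+)}{w_l(k^+)}\,\Pi_k,
\end{equation}
and the free part
\[
 R_{l^-j^-}=0,\qquad
 R_{l^-j^+}=-R_{j^+l^-}^*=\ind_{\{j^-<l^-\}}1_{r_l}S_l^{-1}S_j1_{r_j},\qquad
 R_{l^+j^+}=-1_{r_l}S_l^*HS_j1_{r_j}.
\]
The kernel $K=K_\theta$ is
\begin{equation}\label{eq:K}
 K_{ab}=\kappa_a\kappa_b\Bigl[R_{ab}-\Fh_a^*(Y_{ab}-C_{ab}F_b)
       +(Y_{ba}-C_{ba}F_a)^*\Fh_b-Y_{ba}^*HY_{ab}\Bigr].
\end{equation}
It satisfies $K_{ab}^*=-K_{ba}$. A \emph{site} is a pair $(l,z)$ with $z>r_l$. It carries the two indices $(l^-,z)$ and $(l^+,z)$, in this order, and $J$ has the block $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ at each site. The Fredholm Pfaffian~\cite{Rains} is the sum over finite sets of sites
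\begin{equation}\label{eq:fredholm}
 \Pf(J+K)=\sum_\Sigma\Pf K[\Sigma].
\end{equation}
All these sums converge absolutely, by Proposition~\ref{prop:bounds}.

\begin{theorem}\label{thm:main}
Let $c\ge0$ and $h_0\in\mathcal X$, and let the observations satisfy \eqref{eq:reduced}. Then
\begin{equation}\label{eq:main}
 \mathbb P\bigl(h(t_k,x_k)\le r_k,\ 1\le k\le n\bigr)
 =\oint\cdots\oint\Pf(J+K_\theta)\prod_{k=1}^n\frac{d\theta_k}{2\pi\ii\,(\theta_k-1)},
\end{equation}
where the contours are positively oriented circles about $0$ of radius greater than one.
\end{theorem}

If $k$ is maximal for $\prec$, then $\theta_k$ occurs only in $\kappa_{k^-}$, and its integral sets $\kappa_{k^-}=1$. Two time-like separated points therefore need one integral, and for them $C=0$. If no two observations are comparable, no integral remains, $C=0$, and $T_b(y)=\Pt_{y,s_b}$. So the law along any space-like path is a single Fredholm Pfaffian. For $t_1=\dots=t_n$ and $x_1<\dots<x_n$, the resulting kernel is the one called $JK$ in~\cite{CZ}, and we recover \cite[Theorem~1.1]{CZ}.

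\medskip\noindent\textbf{The $1:2:3$ scaling limit.}
Fix $\rho\in\mathbb R$. For $t>0$ and $\lambda>\max\{|\rho|,-x/t\}$, define kernels on $\mathbb R$ by
\begin{gather*}
 \mathbf S_{t,x}[\varphi](z,z')=\int_{\lambda+\ii\mathbb R}\varphi(w)\,e^{tw^3/3+xw^2-w(z'-z)}\frac{dw}{2\pi\ii},
 \qquad \mathbf S_{t,x}=\mathbf S_{t,x}[1],\\
 \mathbf G_{t,x}=\mathbf S_{t,x}\Bigl[\frac{\rho^2-w^2}{w}\Bigr],\qquad
 \mathbf H_{t,x}=\mathbf S_{t,x}\Bigl[\frac{w}{\rho^2-w^2}\Bigr]+\frac12e^{t\rho^3/3+x\rho^2-\rho(z'-z)}.
\end{gather*}
Put $\mathbf H_{-t,x}=-\mathbf H_{t,x}^*$. For $x\ge0$, let $\mathbf H_{0,x}$ be the composition of $\frac12\operatorname{sgn}(z'-z)e^{-\rho|z-z'|}$ with the heat kernel $e^{x\partial^2}$.

Fix $0=t_0<t_1<\dots<t_n$, positions $x_0,\dots,x_n\ge0$, and $r_1,\dots,r_n\in\mathbb R$. Set $r_0=0$ and $\theta_0=0$. For $0\le k,l\le n$, let
\begin{equation}\label{eq:U}
 \mathbf U_{k,l^-}=\ind_{\{k<l\}}\mathbf S_{t_l-t_k,\,x_k-x_l},\qquad
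 \mathbf U_{k,l^+}=\mathbf H_{t_l-t_k,\,x_k+x_l}.
\end{equation}
Let $\mathbf V_{k,l^\pm}=0$ for $k\ge l$. For $k=l-1,\dots,0$, define successively
\begin{equation}\label{eq:V}
\begin{aligned}
 \mathbf V_{k,l^+}&=(1-\theta_k)\overline1^{r_k}\Bigl(\mathbf S_{t_l-t_k,\,x_l-x_k}
   -\sum_{k<i<l}\mathbf S_{t_i-t_k,\,x_i-x_k}\mathbf V_{i,l^+}\Bigr),\\
 \mathbf V_{k,l^-}&=(1-\theta_k)\overline1^{r_k}\Bigl(\mathbf G_{t_l-t_k,\,-x_l-x_k}
   -\sum_{k<i<l}\mathbf S_{t_i-t_k,\,x_i-x_k}\mathbf V_{i,l^-}\Bigr).
\end{aligned}
\end{equation}
With $\mathbf R_{a\,j^+}=-\mathbf R_{j^+a}^*=\mathbf U_{j,a}^*$ and $\mathbf R_{l^-j^-}=0$, put
\begin{equation}\label{eq:Klimit}
 \mathbf K_{ab}=\kappa_a\kappa_b\Bigl[\mathbf R_{ab}
 -\sum_k\mathbf U_{k,a}^*\mathbf V_{k,b}+\sum_k\mathbf V_{k,a}^*\mathbf U_{k,b}
 -\sum_{k,i}\mathbf V_{k,a}^*\mathbf U_{k,i^+}\mathbf V_{i,b}\Bigr].
\end{equation}
Its Fredholm Pfaffian is taken on $\bigsqcup_{l=1}^n(r_l,\infty)$ with Lebesgue measure.

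\begin{theorem}\label{thm:limit}
Let the boundary rate $c^\eps$ satisfy $\eps^{-1/2}(1-c^\eps)\to\rho$. Let $h_0$ equal $0$ at $\eps^{-1}x_0$ and $-\infty$ elsewhere. Then
\begin{multline*}
 \lim_{\eps\downarrow0}\mathbb P\bigl(h(\eps^{-3/2}t_k,\eps^{-1}x_k)\le2\eps^{-3/2}t_k+\eps^{-1/2}r_k,\ 1\le k\le n\bigr)\\
 =\oint\cdots\oint\Pf(J+\mathbf K_\theta)\prod_{k=1}^n\frac{d\theta_k}{2\pi\ii\,(\theta_k-1)}.
\end{multline*}
\end{theorem}

By \cite[Theorem~1.11]{Chen}, these rescaled heights converge in law to the half-space KPZ fixed point started from a narrow wedge at $x_0$. (The boundary parameter there is $-\rho$.) The right-hand side is thus its joint distribution at $n$ distinct times. We do not take the scaling limit of \eqref{eq:main} for other initial data.

\subsection{Proof strategy and main contributions}
We work first on the lattice. To each space-like curve $\gamma$ we attach a Pfaffian that depends on the heights on and below $\gamma$. On the initial curve it is $\Pf(J+K_\theta)$. It has two properties. It is a martingale as $\gamma$ advances. When $\gamma$ passes through a suitable observation $k$, the integral over $\theta_k$ turns it into the indicator of the $k$th event times the Pfaffian of the other observations. Using these properties alternately proves the lattice formula, and PNG follows by a Poisson limit.

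Several ingredients come from earlier work. Hitting operators were introduced in~\cite{MQR21,MQR}. Their combination with $H$ and $G$, and the shape of the one-time kernel, are due to~\cite{Zhang,CZ}. Our martingale property is a lattice counterpart of the Kolmogorov equation in those papers, and the appendix adapts the estimates of~\cite{CZ}. Imposing an intermediate constraint by an integral against $d\theta/(\theta-1)$ is an idea from the full-space theory~\cite{Joh19,JR21,BL19,Liu22}. Lemma~\ref{lem:cell} is a variant of the one-variable Cauchy and Littlewood summations used for Pfaffian Schur processes~\cite{BBCS}.

The new ingredients are the skew form \eqref{eq:Omega}, the dressing \eqref{eq:dressing}, and the removal identity of Proposition~\ref{prop:removal}. The proof does not use the one-time formula.

\subsection{Outline of the paper}
Section~\ref{sec:martingale} introduces the lattice model and its martingales. Section~\ref{sec:removal} proves the removal identity. Theorems~\ref{thm:lattice} and~\ref{thm:main} are proved in Section~\ref{sec:identification}, and Theorem~\ref{thm:limit} in Section~\ref{sec:limit}. Appendix~\ref{sec:analytic} contains the kernel estimates.

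\section{Pfaffian martingales on the lattice}\label{sec:martingale}
\subsection{The lattice model and its formula}
A vertex $(u,v)\in\Z^2$ has time $u+v$ and position $u-v$. Fix $c\ge0$ and parameters $q_i\in[0,1)$, $i\in\Z$, with $cq_i<1$. For $u\ge v$ and $u+v\ge1$, let the weights $\omega(u,v)=\omega(v,u)$ be independent, with
\[
 \mathbb P(\omega(u,v)\ge i)=(q_uq_v)^i\quad(u>v),\qquad
 \mathbb P(\omega(u,u)\ge i)=(cq_u)^i,\qquad i=0,1,\ldots.
\]
Given initial values $\phi_i\in\Z\cup\{-\infty\}$, $i\ge0$, define
\[
 h(i,-i)=\phi_{|i|},\qquad
 h(u,v)=\max\{h(u-1,v),h(u,v-1)\}+\omega(u,v)\quad(u+v\ge1).
\]
This is half-space last-passage percolation, extended by reflection across the wall $u=v$.

Define commuting convolution operators, for $i,u,v\in\Z$, by
\[
 A_i=(1-q_i)(I-q_i\tau_+)^{-1},\qquad \Lambda_0=I,\quad\Lambda_i=\Lambda_{i-1}A_i,\qquad
 S(u,v)=\Lambda_u(\Lambda_v^*)^{-1}.
\]
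Let $e$ be a lattice edge with earlier endpoint $e^-$ and later endpoint $e^+$, where $e^+$ has time at least zero. Put
\[
 X_e=S(e^-)\,1_{h(e^+)}\,S(e^-)^{-1}.
\]
Since $S(v,u)=(S(u,v)^*)^{-1}$, the mirror image of $e$ carries $X_e^*$. Products along a path are always taken in order of increasing position.

The \emph{initial curve} is the zigzag through the vertices of times $0$ and $-1$. For integers $0\le y<s$, let $I-\Pt_{y,s}$ be the product of the $X_e$ along it from $(y,-y)$ to $(s,-s)$. Explicitly,
\begin{equation}\label{eq:latticehit}
\begin{gathered}
 \Pt_{y,s}=S(y,-y)P_{y,s}S(s,-s)^{-1},\\
 P_{y,s}=\prod_{i=y+1}^sA_{1-i}^*A_i-\prod_{i=y+1}^sA_{1-i}^*\,1_{\max\{\phi_{i-1},\phi_i\}}\,A_i.
\end{gathered}
\end{equation}
Thus $P_{y,s}$ is the hitting kernel of a walk with alternating downward and upward geometric steps. Put $\Pt_{y,s}=0$ for $y\ge s$.

\begin{theorem}\label{thm:lattice}
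Let $p_k=(u_k,v_k)$ satisfy $u_k\ge v_k$ and $u_k+v_k\ge1$. Define $K_\theta$ as in Section~\ref{subsec:formula}, using $s_{k^+}=u_k$, $s_{k^-}=v_k$, $S_k=S(p_k)$, and \eqref{eq:latticehit}. Under \eqref{eq:reduced}, the probability $\mathbb P(h(p_k)\le r_k,\ 1\le k\le n)$ equals the right-hand side of \eqref{eq:main}.
\end{theorem}

We prove this by comparing Taylor coefficients in $c$ and the finitely many relevant $q_i$. \emph{Until the end of Section~\ref{sec:removal}, we fix $N$ and work over the ring of complex polynomials in these variables, modulo monomials of degree $N$.} Over this ring, $A_i^{\pm1}$ and $H$ are banded and $HG=I$. An expectation over a weight is a finite sum. No question of convergence arises.

\subsection{Transfer operators along curves}
For $m\in\Z\cup\{-\infty\}$, let
\[
 \cV(s,m)=\{\Lambda_sg:\ g\text{ finitely supported in }(m,\infty)\}.
\]
Here $\Lambda_s$ may be replaced by $S(s,v)$ for any $v$, since $(\Lambda_v^*)^{\pm1}$ are banded and lower triangular.

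\begin{lemma}\label{lem:edge}
\textup{(i)} Suppose $h(e^+)\le m$ and $f\in\cV(s,m)$. If $e$ lies on the line $u=s$, then $X_ef=f$. If $e$ lies on the line $v=s$, then $X_e^*f=f$.

\textup{(ii)} If the left endpoint of $e$ is $p=(u,v)$, with $u+v\ge1$, then $X_e$ maps finitely supported sequences into $\cV(u,h(p))$.
\end{lemma}
\begin{proof}
The operator $X_e$ is a projection onto $\cV(u',h(e^+))$, where $u'$ is the first coordinate of $e^-$. This gives the first claim of (i), and reflection gives the second. In (ii), $u'=u$ and $h(e^+)\ge h(p)$.
\end{proof}

We describe a path by its time as a function of position $x$. The initial curve $\gamma_0$ equals $0$ for even $x$ and $-1$ for odd $x$. A \emph{curve} is an even function $\gamma\ge\gamma_0$ with increments $\pm1$ that equals $\gamma_0$ outside a finite set. For integers $s,s'$ with $s+s'>0$, let $B^\gamma_{s,s'}$ be the product of the $X_e$ along
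\begin{equation}\label{eq:path}
 x\longmapsto\min\{\gamma(x),\,2s+x,\,2s'-x\},\qquad-2s\le x\le2s',
\end{equation}
with a factor $H$ inserted at the vertex whose position is closest to $0$. This path is $\gamma$ cut off by the lines $v=s$ and $u=s'$. For $s+s'\le0$, put $B^\gamma_{s,s'}=H$. Then $(B^\gamma_{s,s'})^*=-B^\gamma_{s',s}$.

Call a matrix \emph{truncated} if it is banded and its entries vanish at all sufficiently large heights. Each $X_e-I$ is truncated, and so is $B^\gamma_{s,s'}-H$.

\subsection{The martingale property}
\begin{lemma}\label{lem:cell}
Let $m\in\Z\cup\{-\infty\}$ and $m'=m+\omega(u,v)$.

\textup{(i)} If $u>v$, each minor of $A_v^*1_mA_u$ is the expectation of the same minor of $1_{m'}A_v^*A_u1_{m'}$.

\textup{(ii)} If $u=v$, each principal Pfaffian minor of $A_u^*1_mH1_mA_u$ is the expectation of the same Pfaffian minor of $1_{m'}A_u^*HA_u1_{m'}$.
\end{lemma}
\begin{proof}
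For increasing $d$-tuples $Z$ and $Y$,
\[
 \det A_i[Z,Y]=(1-q_i)^d\,q_i^{\sum_j(y_j-z_j)}\,\ind_{\{z_1\le y_1<z_2\le y_2<\dots<z_d\le y_d\}}.
\]
In (i), the minor with rows $Y$ and columns $Y'$ is $\sum_{Z:z_1>m}\det A_v[Z,Y]\det A_u[Z,Y']$. Put $\mu=\min\{y_1,y_1'\}$ and $q=q_uq_v$. In (ii), the Pfaffian minor is $\sum_{Z:z_1>m}\Pf H[Z]\det A_u[Z,Y]$. Put $\mu=y_1$ and $q=cq_u$, and note that the first row of $H[Z]$ has entries $c^{\mu-z_1}\cdot\frac12c^{z_j-\mu-1}$, $j\ge2$.

In both cases $z_1$ ranges over $(m,\mu]$ independently of $z_2,\dots,z_d$, which exceed $\mu$. The summand depends on $z_1$ only through the factor $q^{\mu-z_1}$. So the sum is its value at $m=-\infty$ times $1-q^{\max\{\mu-m,0\}}=\mathbb P(m'<\mu)$. This is the claimed expectation.
\end{proof}

\begin{proposition}\label{prop:martingale}
Let $\gamma'$ arise from $\gamma$ by raising a local minimum to the vertex $p=(u,v)$, $u\ge v$, and doing the same at its mirror image. Fix a skew $2d\times2d$ matrix $D$ and finitely many finitely supported sequences $f_{i,s}$. Put
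\[
 \Phi(\gamma)=\Pf\Bigl[D_{ij}-\sum_{s,s'}f_{i,s}^*B^\gamma_{s,s'}f_{j,s'}\Bigr]_{i,j=1}^{2d}.
\]
Then the average of $\Phi(\gamma')$ over $\omega(p)$ is $\Phi(\gamma)$.
\end{proposition}
\begin{proof}
Let $m=\max\{h(u-1,v),h(u,v-1)\}$ and $m'=h(p)$.

\emph{Bulk: $u>v$.} The product from $(u-1,v)$ to $(u,v-1)$ is $S(u-1,v)\,X\,S(u,v-1)^{-1}$. Here $X=A_v^*1_mA_u$ on $\gamma$, and $X=1_{m'}A_v^*A_u1_{m'}$ on $\gamma'$. The path \eqref{eq:path} changes at $p$ exactly when $s\ge v$ and $s'\ge u$. In that case its part to the right of $p$ depends only on $s'$, and its part to the left only on $s$. If also $s\ge u$, the left part passes the mirror image of $p$, and follows $\gamma$ between the two. The matrix in $\Phi$ therefore has the form
\[
 D'+\beta_1^*X\beta-\beta^*X^*\beta_1+\beta^*X^*D''X\beta,
\]
where $D',D''$ are skew, $\beta,\beta_1$ have finitely supported columns, and these four matrices are the same for $\gamma$ and $\gamma'$.

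The Pfaffian is the top coefficient of the exponential of the associated two-form. This form contains $X$ only through the one-forms given by the rows of $X\beta$. A wedge product of such rows is linear in the minors of $X$. So $\Phi$ is a fixed linear combination of minors of $X$, including the empty minor, and Lemma~\ref{lem:cell}(i) applies.

\emph{Wall: $u=v$.} The path changes exactly when $s,s'\ge u$. Let $S=S(u,u-1)$. Since $S(u-1,u-1)^*S(u-1,u-1)=I$, the product from $(u-1,u)$ to $(u,u-1)$, including $H$, is $(S^*)^{-1}XS^{-1}$. Here $X=A_u^*1_mH1_mA_u$ on $\gamma$, and $X=1_{m'}A_u^*HA_u1_{m'}$ on $\gamma'$. The matrix in $\Phi$ has the form $D'+\beta^*X\beta$. Its Pfaffian is linear in the Pfaffian minors of $X$, and Lemma~\ref{lem:cell}(ii) applies.
\end{proof}

\section{Removing an observation}\label{sec:removal}
In this section we extend $J+K_\theta$ to all curves and compute one of the contour integrals. We take $\theta_k\ne0,1$ throughout.

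\subsection{Admissible matrices}
Consider skew matrices with indices $(l^\pm,z)$, where the heights $z$ of the sites $(l,z)$ are bounded below. We also regard them as bilinear forms, with basis vectors $e_{l^\pm,z}$.

\begin{definition}
Such a matrix $M$ is \emph{admissible} if it has a finite bandwidth $d$ in the height and there is $z_0$ with the following property. For $z>z_0$, the row $(l^-,z)$ of $M-J$ vanishes outside the columns $(j^+,\cdot)$ with $j^-<l^-$.
\end{definition}

Restrict an admissible $M$ to heights at most $L$. For the smallest ray $l^-$ and $z>z_0$, the row $(l^-,z)$ contains only the entry of $J$. So these sites can be deleted without changing the Pfaffian. The same is then true for the next minus ray and $z>z_0+d$, and so on. The Pfaffian of the restriction is thus independent of $L\ge z_0+nd$, and uses only heights at most $z_0+nd$. We call it $\Pf M$.

Admissibility and $\Pf M$ are preserved by the following operations:
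\begin{enumerate}
\item[(a)] multiplying the rows and columns of $l^+$ by a nonzero scalar, and those of $l^-$ by its inverse;
\item[(b)] congruence by $I+\Xi$, where $\Xi$ is finitely supported and strictly triangular in some ordering of the indices.
\end{enumerate}

\begin{lemma}\label{lem:eliminate}
Let $M$ be admissible, with $M_{k^-k^-}=0$ and $M_{k^-k^+}=I$ on $(m,\infty)^2$. For finitely supported $\xi$, put
\[
 \widehat\xi=\xi-\sum_{z>m}M(e_{k^-,z},\xi)\,e_{k^+,z},\qquad
 \widehat M(\xi,\xi')=M(\widehat\xi,\widehat{\xi'}).
\]
Then the rows $(k^\pm,z)$, $z>m$, of $\widehat M$ vanish. On the remaining sites, $\widehat M$ is admissible and $\Pf\widehat M=\Pf M$.
\end{lemma}
\begin{proof}
For $z>m$, we have $\widehat e_{k^+,z}=0$, while $\widehat e_{k^-,z}=e_{k^-,z}$ is orthogonal to every $\widehat\xi$. This gives the first claim. For $l\ne k$ and large $z$, we have $\widehat e_{l^-,z}=e_{l^-,z}$. On the remaining sites, this row can change only in columns $j^+$ with $j^-<k^-<l^-$. So $\widehat M$ is admissible.

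Make the same substitution for the remaining basis vectors in the restriction of $M$ to heights at most $L$. This is a congruence of determinant one, after which the sites $(k,z)$, $z>m$, can be deleted as above. The resulting matrix is admissible with constants independent of $L$, and agrees with $\widehat M$ at heights at most $L-d$. For large $L$, its Pfaffian is $\Pf\widehat M$.
\end{proof}

\subsection{The matrix attached to a curve}
A \emph{test sequence} on $k^+$ is a finitely supported sequence on $(r_k,\infty)$. A test sequence on $k^-$ is a linear combination of the differences $\delta_z-\delta_{z+2i}$, with $z>r_k$ and $i\ge1$. Taking $i$ large shows that each entry of an admissible matrix is its value on a pair of test sequences.

For a ray $a$ of $k$, let $\cT_a$ be the image of the test sequences under $F_a$. The sequence $G(\delta_z-\delta_{z+2i})$ is finitely supported in $[z,\infty)$. Hence $\Fh_a=HF_a$ on test sequences, and
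\begin{equation}\label{eq:test}
 \cT_{k^+}=\cV(u_k,r_k),\qquad
 f\in\cT_{k^-}\ \Longrightarrow\ f,Hf\in\cV(v_k,r_k)\ \text{ and }\ (Hf)^*\Pi_k=0.
\end{equation}
Write $a[f]$ for $f\in\cT_a$, viewed as an element of $\cT=\bigoplus_a\cT_a$. Define a skew form on $\cT$ by
\begin{equation}\label{eq:Omega}
 \Omega(a[f],b[f'])=-f^*\bigl(B^\gamma_{s_a,s_b}+\alpha_{ab}H\bigr)f'.
\end{equation}
The scalars $\alpha_{ab}=\alpha_{ba}$ are as follows. If $a=l^-$ and $b$ is a ray of $j$, with $l^-\le j^-$ and $b\le l^+$, then
\begin{equation}\label{eq:alpha}
 \alpha_{ab}=\frac1{w_l(a)w_l(b)}\times
 \begin{cases}-1,&b\ne l^+,\\(\theta_l-1)^{-1},&b=l^+.\end{cases}
\end{equation}
For all other unordered pairs, $\alpha_{ab}=0$. For a ray $b$ of $j$ and $f\in\cT_b$, define the \emph{dressing}
\begin{equation}\label{eq:dressing}
 \cE_bf=w_j(b)\,b[f]+\sum_{k:\ k^-<j^-,\ k^+<b}(1-\theta_k)w_j(k^+)\;k^+[(I-\Pi_k)f].
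\end{equation}

\begin{proposition}\label{prop:matrix}
There is a unique admissible matrix $M^\gamma$ such that, on test sequences,
\[
 g^*M^\gamma_{ab}\,g'=\kappa_a\kappa_b\,\Omega(\cE_aF_ag,\cE_bF_bg').
\]
Its entries are Laurent polynomials in $\theta$, and $d,z_0$ can be chosen independently of $\theta$. Moreover, $M^{\gamma_0}=J+K_\theta$.
\end{proposition}
\begin{proof}
For any set $\mathcal K$ of observations, the function $w(b)=\prod_{k\in\mathcal K,\,k^+<b}\theta_k$ satisfies the telescoping identity
\begin{equation}\label{eq:telescope}
 w(b)+\sum_{k\in\mathcal K,\ k^+<b}(1-\theta_k)w(k^+)=1.
\end{equation}
In particular, the coefficients in \eqref{eq:dressing} sum to one. Let $a,b$ be rays of $l,j$. Since $\Pi_k$ and $B^\gamma_{s,s'}-H$ are truncated, the $B$-terms in $\Omega(\cE_af,\cE_bf')$ sum to $(Hf)^*f'+f^*Df'$ with $D$ truncated. We claim that the $\alpha$-terms sum to
\begin{equation}\label{eq:alphapart}
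 \begin{cases}
 (Hf)^*(C_{ab}-I)f',&a=l^-<j^-,\\
 -(Hf)^*f',&a=b=l^-,\\
 (\theta_l-1)^{-1}(Hf)^*f',&a=l^-,\ b=l^+,\\
 0,&b=j^+,\text{ and either }a=l^+\text{ or }a=l^->j^-.
 \end{cases}
\end{equation}
The remaining cases follow by skew symmetry.

The last three lines are read directly from \eqref{eq:alpha}. In the first, only the component $l^-$ of $\cE_af$ contributes. Put $w=w_j/w_l$, which corresponds to $\mathcal K=\{k:l^-\le k^-<j^-\}$. Each $k$ in the sum \eqref{eq:C} contributes
\[
 -(1-\theta_k)w(k^+)(Hf)^*(I-\Pi_k)f'.
\]
There is exactly one more term. It comes from the component $b$ of $\cE_bf'$ if $b<l^+$, and from its component $l^+$ otherwise. By \eqref{eq:test}, it equals $-w(\min\{b,l^+\})(Hf)^*f'$ in both cases. Now \eqref{eq:telescope} proves \eqref{eq:alphapart}.

Add the two parts and use $\kappa_{l^-}(1+(\theta_l-1)^{-1})=1$. The multiples of $(Hf)^*f'$ give $J_{ab}+\kappa_a\kappa_bR_{ab}$. What remains has the form $F_a^*DF_b$ with $D$ truncated. This is finitely supported, since $F_b(z,z')$ vanishes unless $z'>r_j$ and $z\ge z'-\mathrm{const}$. The first two assertions follow.

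On the initial curve,
\[
 B^{\gamma_0}_{s_a,s_b}=(I-\Pt_{y_b,s_a})^*H(I-\Pt_{y_a,s_b}).
\]
Every ray $a'$ that occurs in $\cE_a$ has $y_{a'}=y_a$, because $k^+<a$ forces $s_a>0$. By \eqref{eq:T} and \eqref{eq:telescope}, the $B$-terms therefore sum to $-f^*(I-T_a(y_b))^*H(I-T_b(y_a))f'$. Expanding this and adding \eqref{eq:alphapart} gives $J+K_\theta$.
\end{proof}

\subsection{The contour integral}
\begin{proposition}\label{prop:removal}
Suppose that $r_k\le r_l$ for all $l$, that no $l$ satisfies $l\prec k$, and that $\gamma$ passes through $p_k$. Let $M=M^\gamma$, and let $M'$ be the matrix built on $\gamma$ from the observations other than $k$. Then
\begin{equation}\label{eq:removal}
 \oint_{|\theta_k|>1}\Pf M\,\frac{d\theta_k}{2\pi\ii\,(\theta_k-1)}=\ind_{\{h(p_k)\le r_k\}}\Pf M'.
\end{equation}
\end{proposition}
\begin{proof}
Write $p=p_k=(u,v)$, $r=r_k$, $\theta=\theta_k$, and $\zeta=1/\theta$. Let $\alpha'$, $\Omega'$, $\cE'$ be the objects defined without $k$. The integral in \eqref{eq:removal} is the sum of the coefficients of the nonnegative powers of $\theta$ in $\Pf M$. So it suffices to prove two statements.
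\begin{itemize}
\item If $h(p)\le r$, then $\Pf M$ is a polynomial in $\theta$ with value $\Pf M'$ at $\theta=1$.
\item If $h(p)>r$, then $\Pf M$ is a polynomial in $\zeta$ without constant term.
\end{itemize}

\smallskip\noindent\emph{1. The scalar coefficients.}
Call a ray $a$ \emph{low} if $a<k^-$, \emph{middle} if $k^-<a<k^+$, and \emph{high} if $a>k^+$. Since $k$ is minimal, $l^-<k^-$ implies that $l^+$ is high. In particular, all low rays are minus rays, and $w_l(b)=1$ when $l^-\le k^-$ and $b\le k^+$. From \eqref{eq:alpha},
\begin{equation}\label{eq:alphak}
\begin{gathered}
 \alpha_{k^-k^+}=\frac\zeta{1-\zeta},\qquad
 \alpha_{ab}=-1\quad\text{for the other pairs with }a\le k^-,\ a\le b\le k^+,\\
 \alpha_{k^-b}=0\quad(b>k^+),\qquad\alpha_{k^+b}=0\quad(b>k^-).
\end{gathered}
\end{equation}
For rays of the other observations, counting the factors $\theta$ in $w_l(a)w_l(b)$ gives
\begin{equation}\label{eq:alphaother}
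 \alpha_{ab}=\alpha'_{ab}\times\begin{cases}
 \zeta^2,&\text{both rays high},\\ \zeta,&\text{one middle and one high},\\1,&\text{otherwise}.\end{cases}
\end{equation}
Let $\sigma$ act on $\cT$ by multiplying high components by $\theta$ and low components by $\zeta$. Let $b$ be a ray of $j\ne k$. If $k^-<j^-$, then \eqref{eq:dressing} shows that
\begin{equation}\label{eq:gauge}
 \cE_bf\in\sigma\cE'_bf+k^+[\cT_{k^+}].
\end{equation}
If $j^-<k^-$, then all components of $\cE_{j^+}f$ are high, and $\cE_{j^-}f$ has a single, low component. So $\cE_{j^\pm}=\theta^{\mp1}\sigma\cE'_{j^\pm}$. After operation (a), we may therefore use \eqref{eq:gauge} for all $j\ne k$. Finally, $\cE_{k^\pm}f=k^\pm[f]$.

\smallskip\noindent\emph{2. Factorization at $p$.}
For $a\ge k^-$ and $b\ge k^+$, the path \eqref{eq:path} passes through $p$. Cutting it there, with $H$ in the left factor, gives
\begin{equation}\label{eq:factor}
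 B^\gamma_{s_a,s_b}=L_aQ_b,\qquad\text{and}\qquad L_a=Q_a^*B_0\quad\text{if }a\ge k^+.
\end{equation}
Here $B_0$ is the product along $\gamma$ from the mirror image of $p$ to $p$, including $H$. The factors $Q_{k^+}$ and $L_{k^-}$ run along the two sides of the backward cone of $p$. Heights in that cone are at most $h(p)$, so Lemma~\ref{lem:edge} gives
\begin{equation}\label{eq:LQ}
\begin{gathered}
 \operatorname{ran}Q_b\subset\cV(u,h(p)),\qquad Q_{k^+}=I\ \text{ on }\cV(u,h(p)),\\
 f^*L_{k^-}=f^*H\quad\text{if }f,Hf\in\cV(v,h(p)).
\end{gathered}
\end{equation}
For $a\le k^-$ and $a\le b\le k^+$, the path, if nonempty, consists of two straight segments in the same cone. Lemma~\ref{lem:edge}(i) then gives
\begin{equation}\label{eq:roof}
 f^*B^\gamma_{s_a,s_b}f'=f^*Hf'\qquad\text{if }f,Hf\in\cV(s_a,h(p)),\ f'\in\cV(s_b,h(p)).
\end{equation}

Put $m=\max\{h(p),r\}$. Let $f_0=F_{k^-}g$, where $g$ is a test sequence supported above $m$. By \eqref{eq:alphak} and \eqref{eq:LQ},
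\begin{equation}\label{eq:pairing}
\begin{aligned}
 \Omega(k^-[f_0],k^+[f])&=(1-\zeta)^{-1}(Hf_0)^*f&&(f\in\cV(u,m)),\\
 \Omega(k^-[f_0],b[f])&=(Hf_0)^*Q_bf&&(b\text{ high}),
\end{aligned}
\end{equation}
where $(Hf_0)^*=g^*S_k^{-1}$. The first line gives $M_{k^-k^+}=I$ above $m$, and \eqref{eq:roof} gives $M_{k^-k^-}=0$ there. So Lemma~\ref{lem:eliminate} applies. On $\cT$, its substitution replaces $\xi$ by the unique $\widehat\xi\in\xi+k^+[\cV(u,m)]$ that is $\Omega$-orthogonal to all these vectors $k^-[f_0]$. We now compute it.

\smallskip\noindent\emph{3. The case $h(p)\le r$.}
Here $m=r$, so all sites of $k$ are eliminated. The last term in \eqref{eq:gauge} does not affect $\widehat\xi$. Thus $\widehat M$ is defined like $M'$, with $\Omega'$ replaced by
\[
 \Omega_\theta(\xi,\xi')=\Omega(\widehat{\sigma\xi},\widehat{\sigma\xi'}).
\]
Since $h(p)\le r_l$ for every $l$, \eqref{eq:test} allows us to use \eqref{eq:roof} for all $f\in\cT_a$ and $f'\in\cT_b$. By \eqref{eq:alphak}, low rays are then orthogonal to all rays $\le k^+$, and $k^-$ is orthogonal to the middle rays. So the substitution fixes low and middle vectors. For $b$ high, \eqref{eq:pairing} gives
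\[
 \widehat{b[f]}=b[f]-(1-\zeta)\,k^+[(I-\Pi_k)Q_bf].
\]
Put $Z=\theta\bigl(I-(1-\zeta)(I-\Pi_k)\bigr)=I+(\theta-1)\Pi_k$. From \eqref{eq:alphak}, \eqref{eq:alphaother}, \eqref{eq:factor}, and \eqref{eq:LQ},
\[
 \Omega_\theta(a[f],b[f'])=\begin{cases}
 -f^*(L_aZQ_b+\alpha'_{ab}H)f',&a\text{ middle},\ b\text{ high},\\
 -f^*(Q_a^*Z^*B_0ZQ_b+\alpha'_{ab}H)f',&a,b\text{ high}.
 \end{cases}
\]
On middle--middle and low--high pairs, $\Omega_\theta=\Omega'$. On low--low and low--middle pairs, both forms vanish. Hence $\Omega_\theta$ is polynomial in $\theta$ and equals $\Omega'$ at $\theta=1$. Since entries are values on test sequences, $\widehat M$ is polynomial in $\theta$ and equals $M'$ at $\theta=1$. This proves the first statement.

\smallskip\noindent\emph{4. The case $h(p)>r$.}
Here $m=h(p)$, and the sites $(k,z)$ with $r<z\le m$ remain. The last term in \eqref{eq:gauge} has a part in $\cV(u,m)$, which does not affect $\widehat\xi$, and a part spanned by the $S_k\delta_z$ with $r<z\le m$. We remove the latter by operation (b). This is allowed because those rows of $S_k^{-1}F_b$ are finitely supported. Each entry of $\widehat M$ is now a linear combination of numbers $\Omega(\widehat{\sigma\xi},\widehat{\sigma\xi'})$, with coefficients polynomial in $\zeta$. Here $\xi$ and $\xi'$ each lie on one ray and do not depend on $\zeta$.

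Call $\xi=b[f]$ \emph{upper} if $b$ is high, or if $b=k^+$ and $f=S_k\delta_z$ with $r<z\le m$. In the latter case $(Hf_0)^*f=0$, so the second line of \eqref{eq:pairing} holds for all upper vectors. Therefore
\[
 \widehat\xi=b[f]-(1-\zeta)\,k^+[Q_bf]\qquad(\xi\text{ upper}).
\]
If $b<k^+$, then $\Omega(k^-[f_0],b[f])=-g^*F_{k^-}^*(B^\gamma_{v,s_b}-H)f$. This is the pairing of $g$ with a finitely supported sequence independent of $\zeta$. So $\widehat{b[f]}=b[f]-(1-\zeta)k^+[f_1]$, with $f_1\in\cV(u,m)$ independent of $\zeta$. In particular, every $\Omega(\widehat\xi,\widehat{\xi'})$ is regular at $\zeta=0$.

Let $\Omega_B$ be the form \eqref{eq:Omega} without the $\alpha$-term. By \eqref{eq:LQ}, $Q_{k^+}Q_b=Q_b$. So \eqref{eq:factor} gives
\[
 \Omega_B(\eta,\widehat\xi)=\zeta\,\Omega_B(\eta,\xi)\qquad
 \text{if $\xi$ is upper and $\eta$ is supported on rays $\ge k^-$.}
\]
Together with \eqref{eq:alphak} and \eqref{eq:alphaother}, this shows that, for upper $\xi$,
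\[
 \Omega(\widehat{\xi'},\widehat\xi)=\begin{cases}
 O(\zeta),&\xi'\text{ on a ray}\ge k^-,\\O(\zeta^2),&\xi'\text{ upper}.\end{cases}
\]
Now $\sigma$ contributes $\zeta^{-1}$ for each high vector and $\zeta$ for each low vector. Hence all entries of $\widehat M$ are regular at $\zeta=0$, and the whole row $(k^+,m)$ is $O(\zeta)$. This proves the second statement.
\end{proof}

\section{Identification of the Pfaffian formula}\label{sec:identification}
\subsection{The lattice formula}\label{subsec:latticeproof}
\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Label the observations so that $r_1\le\dots\le r_n$, breaking ties by the order of the minus rays. By \eqref{eq:reduced}, $l\prec k$ implies $l<k$. Let $\gamma_k$ be the lowest curve that has $p_1,\dots,p_k$ on or below it. It passes through $p_k$, since no $l<k$ has both $u_l>u_k$ and $v_l>v_k$.

Let $\Psi_k(\gamma)$ be the integral, as in \eqref{eq:main}, of the Pfaffian of the matrix built on $\gamma$ from the observations $k,\dots,n$. Put $\Psi_{n+1}=1$. One passes from $\gamma_{k-1}$ to $\gamma_k$ by finitely many moves of the kind in Proposition~\ref{prop:martingale}. In each move only finitely many values of the new weight contribute. So the Pfaffians before and after the move are computed by one finite family of test sequences, and that proposition applies. Together with Proposition~\ref{prop:removal}, it gives
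\[
 \Psi_k(\gamma_{k-1})=\mathbb E_k\,\Psi_k(\gamma_k)
 =\mathbb E_k\bigl[\ind_{\{h(p_k)\le r_k\}}\Psi_{k+1}(\gamma_k)\bigr],
\]
where $\mathbb E_k$ averages over the weights between the two curves. Iterating, we get
\[
 \Psi_1(\gamma_0)=\mathbb E\prod_{k=1}^n\ind_{\{h(p_k)\le r_k\}}.
\]
By Proposition~\ref{prop:matrix}, this is the asserted identity modulo monomials of degree $N$.

Both sides of the asserted identity are holomorphic on the connected complex domain $\{|q_i|\max(1,|c|)<1\text{ for all }i\}$. For the probability, this follows by summing over the values of the finitely many relevant weights. For the integral, it follows from Proposition~\ref{prop:bounds}. All sums converge locally uniformly, so Taylor coefficients can be computed term by term, and they are the coefficients just compared. Since $N$ is arbitrary, the two functions agree.
\end{proof}

\subsection{Proof of the main theorem}\label{subsec:poisson}
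\begin{proof}[Proof of Theorem~\ref{thm:main}]
For small $\delta>0$, apply Theorem~\ref{thm:lattice} with the same $c$, the same thresholds, the same order of the rays, and
\[
 q_i=\delta,\qquad s_a^\delta=\lceil s_a/\delta\rceil+1,\qquad
 \phi_i=\max\{h_0(y):y\ge0,\ |y-i\delta|\le\delta\}.
\]
We let $\delta\downarrow0$ on both sides. We use the following property of $h_0\in\mathcal X$: its maximum over a closed interval does not change when the interval is enlarged slightly.

\smallskip\noindent\emph{1. The probabilities.}
In the coordinates $(t+x,t-x)$, bulk nucleations have unit intensity. Compare $\omega(u,v)$ with the number of nucleations in $(\delta(u-1),\delta u]\times(\delta(v-1),\delta v]$. The total variation distance is $O(\delta^2)$ for the $O(\delta^{-1})$ relevant cells with $u=v$ or $u+v=1$. It is $O(\delta^4)$ for the $O(\delta^{-2})$ other relevant cells. So we may replace the weights by these counts, with an error $O(\delta)$.

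By \eqref{eq:variational}, in both models a height is then a maximum over chains of nucleations in the backward cone of the observation. A chain scores its length plus the largest initial value in the backward cone of its first point; for the empty chain, that point is the observation. Almost surely there are finitely many relevant nucleations, and none lies on a light ray through another one or through an observation. For small $\delta$, the two models thus have the same chains. The lattice intervals of initial values contain the continuous ones and shrink to them, so the scores also agree. Hence the probabilities converge.

\smallskip\noindent\emph{2. The kernels.}
If $\delta i\to s$, then $\Lambda_i\to e^{s(\tau_+-I)}$ in each norm $\|\cdot\|_\lambda$ of Appendix~\ref{sec:analytic}. So $S_k^{\pm1}$ and the outer factors in \eqref{eq:latticehit} converge to their PNG counterparts.

Consider $P_{y_a,s_b}$. If $y_a>s_b$, its lattice version is zero for small $\delta$. Otherwise, the lattice interval has at least one step, and after scaling by $\delta$ it contains $[y_a,s_b]$ and shrinks to it. Couple the geometric steps with the jumps of $X$, with error $O(\delta)$. Almost surely $X$ has finitely many jumps, and none occurs at an endpoint or at a discontinuity of $h_0$. The two hitting events then agree for small $\delta$. So the hitting kernels converge entrywise.

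The bounds of Proposition~\ref{prop:bounds} are uniform in $\delta$. By dominated convergence, the entries of $K_\theta$, the series \eqref{eq:fredholm}, and the contour integral all converge.
\end{proof}

\section{The \texorpdfstring{$1:2:3$}{1:2:3} scaling limit}\label{sec:limit}
We first put the finite-time formula in a form suited to asymptotics.

\begin{proposition}\label{prop:chain}
Let $h_0$ equal $0$ at $x_0$ and $-\infty$ elsewhere. Suppose $x_0<t_1-x_1$, $t_k+x_k<t_{k+1}-x_{k+1}$ for $1\le k<n$, and $r_1\le\dots\le r_n$. Then \eqref{eq:main} holds with the kernel defined by \eqref{eq:U}--\eqref{eq:Klimit}, where $\mathbf S_{t,x}$, $\mathbf G_{t,x}$, $\mathbf H_{t,x}$ are replaced by $S_{t,x}$, $GS_{t,x}$, $HS_{t,x}$.
\end{proposition}
\begin{proof}
Start with the lattice approximation of Section~\ref{subsec:poisson}, treating $c$ and the $q_i$ as formal variables as in Section~\ref{sec:martingale}. The rays are ordered $1^-<1^+<2^-<\cdots$. All $y_a$ vanish, and all $\Pt_{0,s_a}$ equal one operator, which we call $\Pi_0$. With $\theta_0=0$, put
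\[
 \Theta_k=\theta_1\cdots\theta_{k-1},\qquad Z_k=I-(1-\theta_k)\Pi_k,\qquad D_{k,j}=Z_{k+1}\cdots Z_{j-1}.
\]
For a ray $b$ of $j$, replace \eqref{eq:dressing} by
\[
 \widetilde\cE_bf=\Theta_j\,b[f]+\sum_{1\le k<j}(1-\theta_k)\Theta_k\;k^+[(I-\Pi_k)D_{k,j}f].
\]
Since $D_{k,j}-I$ is truncated, $(\widetilde\cE_b-\cE_b)F_b$ maps into the rays $k^+$, $k<j$, through finitely supported matrices. The dressing is triangular on the plus rays, with banded entries and invertible diagonal $\Theta_k$. So this difference equals $\sum_{k<j}\cE_{k^+}F_{k^+}\Xi_{k,b}$ with $\Xi_{k,b}$ finitely supported. By operation (b), the replacement does not change the Pfaffian.

We repeat the computation of Proposition~\ref{prop:matrix}. The identity
\[
 (1-\theta_k)\Theta_k(I-\Pi_k)D_{k,j}=\Theta_kD_{k-1,j}-\Theta_{k+1}D_{k,j}
\]
shows that the components of $\widetilde\cE_bf$ sum to $D_{0,j}f$. Only $\alpha_{l^-l^\pm}$ are nonzero, and the first line of \eqref{eq:alphapart} becomes $-(Hf)^*D_{l,j}f'$. We obtain \eqref{eq:K} with
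\begin{gather*}
 T_b=I-Z_0D_{0,j}=\sum_{0\le k<j}(1-\theta_k)\Pi_kD_{k,j},\qquad
 C_{l^-b}=\sum_{l<k<j}(1-\theta_k)\Pi_kD_{k,j}.
\end{gather*}
These operators are localized in the sense of Appendix~\ref{sec:analytic}. So the analytic continuation and the Poisson limit of Section~\ref{sec:identification} apply without change. In the limit, $\Pi_0=S_0\overline1^0S_0^{-1}$ with $S_0=e^{x_0\Delta}$.

Put $V_{k,b}=(1-\theta_k)\overline1^{r_k}S_k^{-1}D_{k,j}F_b$. These operators satisfy \eqref{eq:V}, because $D_{k,j}F_b=F_b-\sum_{k<i<j}S_iV_{i,b}$. Also, $Y_{ab}=\sum_{k<j}S_kV_{k,b}$. For $a=l^-$, subtracting $C_{ab}F_b$ removes the terms with $k>l$, and $\Fh_{l^-}^*$ annihilates the term with $k=l$. Finally,
\[
 S_k^*\Fh_{l^-}=S_{t_l-t_k,\,x_k-x_l}1_{r_l},\qquad S_k^*HS_l=HS_{t_l-t_k,\,x_k+x_l}.
\]
Substituting in \eqref{eq:K} gives \eqref{eq:Klimit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
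Write $t^\eps=\eps^{-3/2}t$, $x^\eps=\eps^{-1}x$, and $c=c^\eps$. Proposition~\ref{prop:chain} applies for small $\eps$. Write a height belonging to index $k$ as $2t_k^\eps+\eps^{-1/2}z$, and regard all kernels as functions of the variables $z$.

\smallskip\noindent\emph{1. The convolution kernels.}
Let $t>0$. The kernel $S_{t^\eps,x^\eps}$ is a Laurent coefficient of its symbol, obtained by replacing $\tau_+$ by $W$. Use the circle $W=e^{\sqrt\eps\,w}$, with $w=\lambda+\ii\nu$ and $|\nu|\le\pi/\sqrt\eps$. Then
\begin{gather*}
 \eps^{-1/2}S_{t^\eps,x^\eps}(z,z')=\int e^{\chi(w)-w(z'-z)}\frac{dw}{2\pi\ii},\\
 \chi(w)=2t^\eps\bigl(\sinh(\sqrt\eps w)-\sqrt\eps w\bigr)+2x^\eps\bigl(\cosh(\sqrt\eps w)-1\bigr).
\end{gather*}
We have $\chi(w)\to tw^3/3+xw^2$ locally uniformly, and
\[
 \operatorname{Re}\chi(w)=\chi(\lambda)-2\bigl(t^\eps\sinh(\sqrt\eps\lambda)+x^\eps\cosh(\sqrt\eps\lambda)\bigr)\bigl(1-\cos(\sqrt\eps\nu)\bigr).
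\]
If $t\lambda+x>0$, this is at most $C-\nu^2/C$ on the whole contour, for small $\eps$.

The symbol of $G$ on $|W|>1$ is $\mathsf g(W)=2(1-cW)(1-c/W)/(W-1/W)$. Summing two geometric series shows that $H-\frac12\sum_{i\in\Z}c^{i-1}\tau_+^i$ has symbol $1/\mathsf g(W)$ on $|W|>\max\{c,1/c\}$. For $\lambda>|\rho|$, both $\eps^{-1/2}\mathsf g$ and its reciprocal are bounded on the contour by $C(1+|w|^2)$, and $\eps^{-1/2}\mathsf g\to(\rho^2-w^2)/w$. The subtracted series contributes $\frac1{2c}e^{\chi(\rho_\eps)-\rho_\eps(z'-z)}$ to $HS_{t^\eps,x^\eps}$, where $\rho_\eps=-\eps^{-1/2}\log c\to\rho$. Hence
\[
 \eps^{-1/2}S_{t^\eps,x^\eps}\to\mathbf S_{t,x},\qquad
 \eps^{-1}GS_{t^\eps,x^\eps}\to\mathbf G_{t,x},\qquad
 HS_{t^\eps,x^\eps}\to\mathbf H_{t,x}.
\]
Fix $\lambda_0>|\rho|$ larger than all the ratios $|x|/t$ that occur. For each $\lambda\ge\lambda_0$ and small $\eps$, the first two kernels are bounded by $C_\lambda e^{-\lambda(z'-z)}$. The third is bounded by $Ce^{\lambda_0|z-z'|}$. The third limit and bound extend to $t<0$ by transposition. For $t=0$ and $x\ge0$, they follow from the explicit entries of $H$, the central limit theorem, and the uniformly bounded exponential moments of $\sqrt\eps\,(X(x^\eps)-X(0))$. When $t=x=0$, convergence off the diagonal is enough.

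\smallskip\noindent\emph{2. The Fredholm Pfaffian.}
Multiply each minus row and column of the kernel by $\eps^{-1/2}$. Every internal sum then becomes a Riemann sum in the normalized kernels of Step~1, and each site in \eqref{eq:fredholm} receives the weight $\eps^{1/2}$. For the normalized $V_{k,b}$, with $b$ a ray of $j$, descending induction in \eqref{eq:V} gives
\[
 |V_{k,b}(z,z')|\le C_\lambda\ind_{\{z\le r_k\}}e^{-\lambda(z'-z)}\qquad(z'>r_j,\ \lambda\ge\lambda_0).
\]
In the induction, use the exponent $\lambda+1$ for $V_{i,b}$, so that the intermediate sum converges. These bounds imply \eqref{eq:blocks} for the terms of \eqref{eq:Klimit}, with any $\lambda>\lambda_0$ and uniformly for small $\eps$. As in the appendix, \eqref{eq:weighted} follows. Dominated convergence now applies to the internal sums, the Pfaffian series, and the contour integral.
\end{proof}

\appendix
\section{Analytic properties of the Fredholm Pfaffian}\label{sec:analytic}
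Here $c$ and the $q_i$ may be complex. Let $\lambda_0=\log\max\{1,|c|\}$ and fix $\lambda>\lambda_0$. In the lattice case, assume $|q_i|<e^{-\lambda}$. Choose $\eta_l\in(\lambda_0,\lambda)$ with $\eta_l<\eta_j$ whenever $j^-<l^-$, and put $\eta_{l^\mp}=\pm\eta_l$.

\begin{proposition}\label{prop:bounds}
For both models, the sums defining $K_\theta$ converge absolutely, and there are $C,\beta>0$ such that
\begin{equation}\label{eq:weighted}
 e^{\eta_az+\eta_bz'}|K_{ab}(z,z')|\le Ce^{-\beta(z+z')}.
\end{equation}
The series \eqref{eq:fredholm} converges absolutely. All bounds are locally uniform in $(\theta,c,q)$, and uniform for small $\delta$ in the approximation of Section~\ref{subsec:poisson}.
\end{proposition}
\begin{proof}
For a convolution operator, let $\|D\|_\lambda=\sum_z|D(0,z)|e^{\lambda|z|}$. This norm is submultiplicative. It is finite for $S_{t,x}$ and $A_i^{\pm1}$, and $\|A_i^{\pm1}\|_\lambda=1+O(|q_i|)$ as $q_i\to0$.

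Call a kernel $Y$ \emph{localized} if $|Y(z,z')|\le Ce^{-\lambda|z|-\lambda z'}$ on $\Z^2$. This property is preserved by multiplication, on either side, by projections and by convolution operators of finite norm. It is also preserved by right multiplication by $G$, which is lower triangular with bounded entries. The projection $\overline1^r$ is localized, and hence so is $\Pi_k$.

Let $h_*\ge0$ bound the initial data on the relevant interval. A path from $z$ to $z'$ that visits a height at most $h_*$ has total variation $V\ge|z|+z'-2h_*$. For the continuous walk on $[y,s]$, we have $\mathbb Ee^{\lambda V}=e^{2(s-y)(e^\lambda-1)}$. For the lattice walk, the sum of the absolute path weights times $e^{\lambda V}$ is a product of norms $\|A_i\|_\lambda$. So $P_{y,s}$ is localized, with the stated uniformity. It follows that $Y_{ab}$ and $C_{ab}F_b$ are localized.

The entries of $H$, $HS_l$, and $S_l^*HS_j$ are bounded by $Ce^{\lambda_0|z-z'|}$. For localized $Y,Y'$, heights $z,z'$ bounded below, and each $\lambda'\in[\lambda_0,\lambda]$, we obtain
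\begin{equation}\label{eq:blocks}
\begin{gathered}
 |\Fh_{l^-}^*Y(z,z')|+|Y'^*HY(z,z')|\le Ce^{-\lambda(z+z')},\qquad
 |\Fh_{l^+}^*Y(z,z')|\le Ce^{\lambda_0z-\lambda z'},\\
 |R_{l^+j^+}(z,z')|\le Ce^{\lambda_0(z+z')},\qquad
 |R_{l^-j^+}(z,z')|\le C\ind_{\{j^-<l^-\}}e^{-\lambda'(z-z')}.
\end{gathered}
\end{equation}
Taking $\eta_l<\lambda'<\eta_j$ in the last bound gives \eqref{eq:weighted}.

The two weights at a site cancel in $\Pf K[\Sigma]$. If $\Sigma$ has $m$ sites, of heights $z_1,\dots,z_m$, Hadamard's inequality gives
\[
 |\Pf K[\Sigma]|\le(2m)^{m/2}C^m\prod_{i=1}^me^{-2\beta z_i}.
\]
The sum over all such $\Sigma$ is at most $(2m)^{m/2}C_1^m/m!$, which is summable in $m$.
\end{proof}

\end{document}
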